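\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bin}{\{0,1\}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\rK}{\mathsf{rK}}
\newcommand{\pK}{\mathsf{pK}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\NW}{\mathrm{NW}}
\newcommand{\Tab}{\mathrm{Tab}}
\newcommand{\MINKT}{\mathsf{MINKT}}
\newcommand{\DistNP}{\mathsf{DistNP}}
\newcommand{\AvgBPP}{\mathsf{AvgBPP}}
\DeclareMathOperator*{\Exp}{{\bf E}}
\DeclareMathOperator*{\Prob}{{\bf Pr}}

\title{Hitting Set Generators with Optimal Advice\\ and Their Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

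\begin{document}
\maketitle

\begin{abstract}
A black-box hitting set generator turns an $n$-bit string $x$ into a list of $m$-bit strings, so that $x$ can be efficiently reconstructed from short advice and any dense test that rejects the whole list. Ideally, the list has polynomial size and the advice has $m+O(\log n)$ bits. The disperser of Ta-Shma, Umans, and Zuckerman attains these parameters, but comes with no efficient reconstruction. The known constructions with efficient reconstruction either lose polylogarithmically many bits or let the advice depend on the coins of the reconstruction. For this reason, several worst-case theorems of meta-complexity are known with logarithmic error for public-coin Kolmogorov complexity ($\pK^\poly$) but not for private-coin Kolmogorov complexity ($\rK^\poly$).

We construct, unconditionally, a generator with seed length $O(\log n)$ and a randomized polynomial-time reconstruction that takes $m+O(\log n)$ bits of advice, fixed independently of its coins. This has the following consequences.
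\begin{enumerate}
\item Efficiently distinguishing all compressible strings from random ones is equivalent to approximating $\rK^\poly$ within a logarithmic gap in the worst case. It is also equivalent to compressing \emph{every} string, and every outcome of every samplable distribution, with logarithmic overhead and no shared randomness.
\item If $\mathsf{NP}$ is easy on average for errorless randomized algorithms, then $\rK^\poly$ and $\pK^\poly$ agree on all strings up to a logarithmic term, and worst-case symmetry of information holds for $\rK^\poly$ with logarithmic error.
\end{enumerate}
The main idea is to cut $x$ at a position defined by the test, rather than by the entropy of a source, and to reconstruct the two sides one after the other.
\end{abstract}

\tableofcontents

\section{Introduction}

The generator of Nisan and Wigderson \cite{NW94} converts a hard string into pseudorandom ones. Trevisan \cite{Tre01} observed that its security proof is a compression scheme. The generator maps $x\in\bin^n$ and a $d$-bit seed to an $m$-bit string. If a test tells the outputs apart from uniform strings, then a \emph{reconstruction} procedure recovers $x$ from the test and an advice string of some length $a$. In a \emph{hitting set generator}, reconstruction is only required when the test accepts many strings and rejects all $2^d$ outputs. Such a generator is also called a reconstructive disperser \cite{Uma09}.

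Both $d$ and $a$ matter in applications. A seed of length $O(\log n)$ lets us enumerate the outputs, and $a-m$ measures how much of the hardness of $x$ is wasted. Counting shows that $a\ge m-d-O(1)$ (Proposition~\ref{p:lower}), and a logarithmic seed is necessary already for dispersers \cite{RT00}. The natural target is therefore $d=O(\log n)$ and $a=m+O(\log n)$. Each known construction misses it in some respect.
\begin{enumerate}
\item Trevisan's generator can have seed length $O(\log n)$, but then its advice has length $n^{\delta}m$ for a constant $\delta>0$. The generators of Shaltiel and Umans \cite{SU05,Uma03} have seed length $O(\log n)$ and advice length $\poly(m,\log n)$.
\item The generator of Raz, Reingold, and Vadhan \cite{RRV02} has seed length $O(\log^3 n)$ and a randomized reconstruction with $m+O(\log^3 n)$ bits of advice; see also \cite{BLM05}.
\item The direct product generator \cite{Hir20a,Hir20b} needs only $m+O(\log n)$ bits of advice, but its seed is long and the advice is a function of the coins of the reconstruction.
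\item The disperser of Ta-Shma, Umans, and Zuckerman \cite{TUZ07} has seed length $O(\log n)$ and entropy loss $O(\log n)$. Its analysis is a counting argument, which gives a reconstruction by exhaustive search.
\end{enumerate}
This leaves the following question: \emph{Is there a hitting set generator with a logarithmic seed whose reconstruction runs in polynomial time from a fixed advice string of length $m+O(\log n)$?}

\subsection{Reconstruction in Meta-Complexity}

The question is most visible in the study of time-bounded Kolmogorov complexity. Let $\K^t(x)$ be the length of a shortest program that prints $x$ in time $t$. The measure $\rK^t$ lets the program toss private coins. The measure $\pK^t$ \cite{GKLO22} also lets the program be chosen \emph{after} the coins are tossed, which amounts to randomness shared by the compressor and the decompressor. Thus $\pK^t\le\rK^t\le\K^t$.

Hirahara \cite{Hir18} used reconstruction to reduce the worst-case approximation of $\K^t$ to its average-case version. His additive error is $\widetilde O(\sqrt{s})$ for strings of complexity $s$. The error drops to $O(\log t)$ when suitable pseudorandom generators exist \cite{Hir20b}, as they do if $\DistNP\subseteq\mathsf{AvgP}$ \cite{BFP05}. No such generators are known to follow from $\DistNP\subseteq\AvgBPP$. Under that hypothesis, Goldberg, Kabanets, Lu, and Oliveira \cite{GKLO22} obtained logarithmic error for $\pK^t$, which tolerates coin-dependent advice.

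For $\rK^t$ the advice must be fixed, and to our knowledge the best worst-case error so far is the $O(\log^3 t)$ that comes from \cite{RRV02}. The difference matters, since searching over $\log^3 t$ bits takes quasi-polynomial time. The same loss appears in \cite{HILNO23}. It appears again in the recent work \cite{GHLLO26}, where an inequality has error $O(\log n)$ with public coins and $O(\log^3 n)$ with private coins.

Logarithmic error for $\rK^t$ has been reached in two settings, both for \emph{most} strings drawn from a samplable distribution.
\begin{enumerate}
\item Hirahara, Kabanets, Lu, and Oliveira \cite{HKLO24} obtained errorless average-case search-to-decision reductions. They combined a reconstructive disperser from \cite{Hir20c} with the non-reconstructive disperser of \cite{TUZ07}.
\item Hirahara, Lu, and Nanashima \cite{HLN24} proved an average-case coding theorem for $\rK^\poly$, assuming that one-way functions do not exist.
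\end{enumerate}

\subsection{Our Results}

We answer the question above affirmatively, and use the resulting generator to obtain logarithmic error for $\rK^\poly$ on \emph{all} strings. We describe the applications first.

\subsubsection{Worst-Case Compression without Shared Randomness}

Our hypothesis is a weak form of average-case easiness.

\begin{definition}\label{d:tester}
An \emph{incompressibility tester} is a probabilistic polynomial-time algorithm $A$ for which there is a constant $b$ such that, for all $N\ge1$ and $\tau\ge\max\{N,2\}$,
\begin{enumerate}
\item[(a)] if $w\in\bin^N$ and $\K^\tau(w)\le N-b\log\tau$, then $\Prob_A[A(w,1^\tau)=1]\le 1/10$, and
\item[(b)] $\Prob_{w\sim\bin^N,\,A}[A(w,1^\tau)=1]\ge 9/10$.
\end{enumerate}
\end{definition}

A tester exists if $\MINKT=\{(w,1^\tau,1^s):\K^\tau(w)\le s\}$ has an errorless randomized heuristic for uniformly random $w$. In particular, one exists if $\DistNP\subseteq\AvgBPP$ (Proposition~\ref{p:avg}).

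\begin{theorem}\label{t:equiv}
The following are equivalent. Throughout, $t\ge\max\{|x|,2\}$.
\begin{enumerate}
\item\label{i:tester} An incompressibility tester exists.

\item\label{i:gap} \emph{\textbf{(Worst-Case Approximation of $\rK^t$)}} For some polynomial $p$, the following promise problem on inputs $(x,1^s,1^t)$ is in $\mathsf{prBPP}$:
\[
\mathsf{YES}\colon\ \rK^t(x)\le s,\qquad\qquad \mathsf{NO}\colon\ \rK^{p(t)}(x)>s+\log p(t).
\]

\item\label{i:compress} \emph{\textbf{(Universal Compression)}} There are a polynomial $p$ and a probabilistic polynomial-time algorithm that, on every input $(x,1^t)$, outputs with probability at least $9/10$ a program $\Pi$ such that
\[
|\Pi|\le \pK^t(x)+\log p(t)
\]
and $\Pi$ prints $x$ within $p(t)$ steps with probability at least $2/3$ over its own coins.

\item\label{i:coding} \emph{\textbf{(Worst-Case Efficient Coding)}} For every polynomial-time samplable family $\{\D_n\}$, with $\D_n$ over $\bin^n$, there are a polynomial $p$ and probabilistic polynomial-time algorithms $E$ and $D$ with the following property. For every $n$ and every $x$ in the support of $\D_n$, with probability at least $9/10$ the codeword $v=E(x)$ satisfies
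\[
|v|\le\log\frac1{\D_n(x)}+\log p(n)\qquad\text{and}\qquad \Prob_D[D(1^n,v)=x]\ge\frac23 .
\]
\end{enumerate}
\end{theorem}

The implication (Item~\ref{i:tester} $\Rightarrow$ Item~\ref{i:gap}) is a worst-case to average-case reduction for $\rK^t$. The implication (Item~\ref{i:gap} $\Rightarrow$ Item~\ref{i:compress}) is a worst-case search-to-decision reduction for the gap problem. Both have logarithmic error, and neither uses a derandomization assumption.

\subsubsection{Public Coins versus Private Coins, and Symmetry of Information}

Under the same hypothesis, shared randomness shortens the description of any string by at most a logarithmic amount. We also obtain the private-coin form of the symmetry of information that is known for $\K^\poly$ under $\DistNP\subseteq\mathsf{AvgP}$ \cite{Hir22,GK22} and for $\pK^\poly$ under $\DistNP\subseteq\AvgBPP$ \cite{GKLO22}.

\begin{theorem}\label{t:soi}
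If an incompressibility tester exists, then there is a polynomial $p$ such that for all $n\ge2$, all $x,y\in\bin^n$, and all $t\ge 2n$,
\begin{align*}
\rK^{p(t)}(x)&\le\pK^t(x)+\log p(t),\\
\rK^{p(t)}(x)+\rK^{p(t)}(y\mid x)&\le\pK^t(xy)+\log p(t).
\end{align*}
\end{theorem}

Consequently, any super-logarithmic separation between $\rK^\poly$ and $\pK^\poly$ would prove that $\DistNP\not\subseteq\AvgBPP$.

\subsubsection{A Hitting Set Generator with Optimal Advice}

The tests that arise above are randomized algorithms, and their acceptance probabilities need not be close to $0$ or $1$. We therefore allow real-valued tests.

\begin{definition}
A \emph{test} on $m$ bits is a function $T\colon\bin^m\to[0,1]$, and $\mu(T)$ denotes its average. An oracle for $T$ answers a query $w$ with a fresh bit that equals $1$ with probability $T(w)$. We say that $T$ \emph{$\gamma$-avoids} a set $S\subseteq\bin^m$ if $T(w)\le\mu(T)-\gamma$ for every $w\in S$.
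\end{definition}

\begin{theorem}\label{t:main}
There are a constant $c$, a deterministic algorithm $H$, a randomized algorithm $\Enc$, and a randomized oracle algorithm $\Dec$ such that the following holds for all $n\ge2$, $m\ge0$, $k\ge1$, and $x\in\bin^n$. All three algorithms receive $n,m,k$ in unary and run in polynomial time.
\begin{enumerate}
\item $H(x)$ is a nonempty list of at most $(nk)^c$ strings of length $m$.
\item If a test $T$ $(1/k)$-avoids $H(x)$, then there is a string $\alpha$ with
\[
|\alpha|\le m+c\log(nk)\qquad\text{and}\qquad\Prob[\Dec^T(\alpha,1^\lambda)=x]\ge1-2^{-\lambda}\ \text{ for every }\lambda\ge1 .
\]
Moreover, $\Enc(x)$ outputs such a string with probability at least $(nk)^{-c}$.
\end{enumerate}
\end{theorem}

The theorem is unconditional. It gives an efficient decoder for a disperser with the seed length and entropy loss of \cite{TUZ07}, up to constant factors. It has three limitations. The reconstruction is randomized, so we obtain statements about $\rK^t$ and not about $\K^t$. It runs in time $\poly(n)$, and is not local as in \cite{SU05,Uma03}. Finally, the generator is a hitting set generator, and we do not improve the seed length of extractors.

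\section{Proof Overview}

The outline follows the information-theoretic construction of \cite{TUZ07}, whose three ingredients are known.
\begin{enumerate}
\item A source can be split into two blocks, so that the second supplies a seed for the first \cite{NT99}.
\item Entropy missed by one extractor can be collected by a second one \cite{WZ99,RRV02}.
\item The advice of the Nisan--Wigderson generator is a shorter representation of its input \cite{ISW00,TUZ07}.
\end{enumerate}
In the original analysis, the first two steps rest on the chain rule for entropy. We cannot use that argument, since time-bounded complexity is not known to obey a chain rule. Our contribution is to carry out these steps for a single string and a single test, with an efficient decoder in every case.

\subsection{The Generator}

\paragraph{Cutting the string.}
Let $G(u,z)$ be the generator of \cite{RRV02}, with its $O(\log^3n)$-bit seed $z$ included in the output. We try only polynomially many seeds, namely the outputs of a crude generator applied to $x$ itself. The crude generator has a short seed and needs about $n^{1/8}$ bits of advice per output bit. We apply $G$ to every prefix $u_j$ of $x$.

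Suppose that $T$ avoids all these strings, and consider the test $z\mapsto T(G(u_j,z))$. If its average is noticeably below $\mu(T)$, then $T$ breaks $G(u_j,\cdot)$ on \emph{uniform} seeds, and $u_j$ can be reconstructed from about $m$ bits. Otherwise, this test avoids the crude generator, and $x$ can be reconstructed from $u_j$ and few additional bits. At the first $j$ where the second case occurs, we use the first case for $u_{j-1}$ and the second for $u_j$. The total advice is at most $m+n^{1/4}$.

\paragraph{Absorbing the excess.}
We use this generator only for the first $m-n^{1/4}$ output bits. If $T$, averaged over the remaining bits, still avoids it, then the advice has about $m$ bits. Averaging costs no advice, because our tests are real-valued. Otherwise, some output $w_1$ of the generator has a good average. We put $w_1$ in the advice, and are left with the test $T(w_1,\cdot)$ on only $n^{1/4}$ bits.

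\paragraph{Shortening the string.}
For so short a test, the advice of the crude generator has at most $\sqrt n$ bits, and it is one of polynomially many strings computable from $x$. We apply the whole construction recursively to each of them. A level with input length $n$ costs $O(\log n)$ bits of seed and advice, and these costs sum geometrically.

\subsection{From Testers to Compression}

Every string in $H(x)$ is computable from $x$ and $O(\log n)$ further bits. If $m$ slightly exceeds $\pK^t(x)$, then all these strings are compressible, so a tester avoids $H(x)$. The advice then forms a private-coin program for $x$. Since good advice can be sampled and checked, such a program can also be found.

\section{Preliminaries}

\subsection{Notation}

Logarithms are in base $2$, and $[n]=\{1,\dots,n\}$. We write $x_{[j]}$ for the first $j$ bits of $x$, and $z|_S$ for the bits of $z$ indexed by $S$. For real functions on $\bin^\ell$, let $\langle\phi,\psi\rangle=\Exp_y[\phi(y)\psi(y)]$.

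Fix an efficient universal machine $U$. Let $U(\Pi,y;r)$ denote its run on program $\Pi$, auxiliary input $y$, and random tape $r$. An omitted $y$ is empty, and the minimum of an empty set is $\infty$.
\begin{itemize}
\item $\K^t(x)$ is the least $|\Pi|$ such that $U$ prints $x$ from $\Pi$ within $t$ steps without reading $r$.
\item $\rK^t(x\mid y)$ is the least $|\Pi|$ such that $U(\Pi,y;r)$ prints $x$ within $t$ steps for at least $2/3$ of all $r\in\bin^t$.
\item $\pK^t(x)$ is the least $s$ such that, for at least $2/3$ of all $r\in\bin^t$, some $\Pi$ with $|\Pi|\le s$ makes $U(\Pi;r)$ print $x$ within $t$ steps.
\end{itemize}

\subsection{Useful Tools}

The first tool is the concatenation of a Reed--Solomon code with the Hadamard code.

\begin{theorem}[See \cite{STV01}]\label{t:code}
For all integers $n\ge2$ and $1/\beta\ge2$, there is a map $C\colon\bin^n\to\bin^{2^\ell}$ with $\ell=O(\log(n/\beta))$, computable in time $\poly(n/\beta)$, with the following property. Write $\chi_x(y)=(-1)^{C(x)[y]}$ for $y\in\bin^\ell$. Given $\psi\colon\bin^\ell\to\{\pm1\}$, one can list all $x$ with $\langle\psi,\chi_x\rangle\ge\beta$ in deterministic time $\poly(n/\beta)$.
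\end{theorem}

\begin{lemma}\label{l:soft}
For every $\psi\colon\bin^\ell\to[-1,1]$, the set $\{x:\langle\psi,\chi_x\rangle\ge\beta\}$ has size $\poly(n/\beta)$. If $\psi$ has rational values, the set can be computed in time polynomial in $n/\beta$ and the length of $\psi$.
\end{lemma}
\begin{proof}
Let $\psi_\theta(y)$ be $1$ if $\psi(y)>\theta$ and $-1$ otherwise. For $\theta$ uniform in $[-1,1]$, we have $\Exp_\theta[\psi_\theta]=\psi$. Hence every $x$ in the set satisfies $\langle\psi_\theta,\chi_x\rangle\ge\beta$ for some $\theta$. There are at most $2^\ell+1$ distinct functions $\psi_\theta$. Apply Theorem~\ref{t:code} to each of them, and filter the results.
\end{proof}

Sets $S_1,\dots,S_m\subseteq[d]$ of size $\ell$ form a \emph{weak $(\ell,\rho)$-design} if $\sum_{j<i}2^{|S_i\cap S_j|}\le\rho(m-1)$ for every $i$.

\begin{theorem}[\cite{RRV02}]\label{t:design}
For all $\ell$ and $m$, a weak $(\ell,\rho)$-design with $m$ sets can be constructed in time $\poly(m,d)$, where $d=\ell\lceil\ell/\ln\rho\rceil$ if $\rho>1$, and $d=O(\ell^2\log(2m))$ if $\rho=1$.
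\end{theorem}

\begin{theorem}[\cite{NN93}]\label{t:bias}
For all $m\ge1$ and $0<\varepsilon<1$, one can construct in time $\poly(m/\varepsilon)$ a multiset $B\subseteq\bin^m$ on which every nonzero parity has bias at most $\varepsilon$.
\end{theorem}

\begin{theorem}[\cite{LOZ22}]\label{t:loz}
For every polynomial-time samplable family $\{\D_n\}$, with $\D_n$ over $\bin^n$, there is a polynomial $q$ such that $\pK^{q(n)}(x)\le\log\frac1{\D_n(x)}+\log q(n)$ for every $x$ in the support of $\D_n$.
\end{theorem}

The next fact follows by composing programs.

\begin{fact}\label{f:closure}
Let $t\ge2$. If a fixed deterministic algorithm computes $w$ from $x$ and a string $\sigma$ in time $u$, then $\pK^{\poly(t+u)}(w)\le\pK^t(x)+2|\sigma|+O(\log t)$.
\end{fact}

\section{Hitting Set Generators with Optimal Advice}

We first prove Theorem~\ref{t:main} for gaps close to $1/2$, and then remove this restriction in Section~\ref{s:general}. We use the following terminology.

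\begin{definition}
A string $\alpha$ \emph{decodes to $x$ under $T$} if $\Prob[\Dec^T(\alpha,1^\lambda)=x]\ge1-2^{-\lambda}$ for every $\lambda\ge1$. A triple $(H,\Enc,\Dec)$ is an \emph{$(n,m,\gamma)$-generator with advice $a$ and cost $s$} if, for every $x\in\bin^n$,
\begin{itemize}
\item $H(x)$ is a nonempty list of at most $2^s$ strings of length $m$,
\item $\Enc(x)$ always outputs at most $a$ bits, and
\item for every test $T$ that $\gamma$-avoids $H(x)$, the output of $\Enc(x)$ decodes to $x$ under $T$ with probability at least $2^{-s}$.
\end{itemize}
\end{definition}

All our generators are uniform in their parameters. When a decoder calls at most two other decoders, it gives each the parameter $\lambda+1$, so its own error is at most $2^{-\lambda}$. Advice strings are concatenations of fields. The length of each field, except possibly the last, is determined by the parameters and the earlier fields.

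\begin{theorem}\label{t:half}
There is a constant $c$ such that, for all $n\ge2$ and $m\ge0$, there is a polynomial-time $(n,m,\frac12-\frac1n)$-generator with advice $m+c\log n$ and cost $c\log n$.
\end{theorem}

\subsection{Reconstruction from Real-Valued Tests}

Fix $n\ge2$ and put $\eta=1/(4n^2)$. Let $C$ be the code of Theorem~\ref{t:code} with $\beta=\eta/2$, so that $\ell=O(\log n)$. Given a weak $(\ell,\rho)$-design $S_1,\dots,S_m\subseteq[d]$ with $\rho$ an integer, define
\[
\NW(x,z)=\bigl(C(x)[z|_{S_1}],\dots,C(x)[z|_{S_m}]\bigr)\qquad\text{for }z\in\bin^d .
\]
For $i\in[m]$, $\zeta\in\bin^{d-\ell}$, and $y\in\bin^\ell$, let $z(\zeta,y)$ be the seed that equals $y$ on $S_i$ and $\zeta$ elsewhere. For $j<i$, the $j$-th bit of $\NW(x,z(\zeta,y))$ depends on only $|S_i\cap S_j|$ bits of $y$. Let $\Tab(x,i,\zeta)$ be the concatenation of the truth tables of these $i-1$ functions, padded with zeros to $\rho m$ bits.

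The next lemma is the usual analysis of this generator \cite{NW94,Tre01,RRV02}, arranged so that the advice does not depend on the answers of the oracle. Note that $\Tab(x,i,\zeta)$ does not depend on the test.

\begin{lemma}\label{l:nw}
There is a randomized oracle algorithm $R$, running in time $\poly(n,d,\rho,\lambda)$, with the following property. Let $1\le m\le n$ and $x\in\bin^n$, and let $V$ be a test on $d+m$ bits such that
\[
\mu(V)-\Exp_{z}\bigl[V(z,\NW(x,z))\bigr]\ge\frac1{2n}.
\]
Then, with probability at least $n^{-O(1)}$ over uniformly random $i$, $\zeta$, and $f\in\bin^{O(\log n)}$,
\[
\Prob\bigl[R^V(i,\zeta,f,\Tab(x,i,\zeta),1^\lambda)=x\bigr]\ge1-2^{-\lambda}\qquad\text{for every }\lambda\ge1 .
\]
\end{lemma}

\begin{proof}
For $0\le i\le m$, let $h_i=\Exp_{z,\,v}[V(z,\NW(x,z)_{[i]},v)]$, where $v$ is uniform in $\bin^{m-i}$. By assumption, $h_0-h_m\ge1/(2n)$. For fixed $i\in[m]$ and $\zeta$, define
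\[
g(y,b)=\Exp_{v\sim\bin^{m-i}}\Bigl[V\bigl(z(\zeta,y),\,\NW(x,z(\zeta,y))_{[i-1]},\,b,\,v\bigr)\Bigr],
\qquad
\phi_{i,\zeta}(y)=\frac{g(y,1)-g(y,0)}2 .
\]
Checking the two values of $C(x)[y]$ shows that
\[
\frac{g(y,0)+g(y,1)}2-g\bigl(y,C(x)[y]\bigr)=\phi_{i,\zeta}(y)\,\chi_x(y).
\]
Averaging over $y$ and $\zeta$ gives $h_{i-1}-h_i=\Exp_\zeta\langle\phi_{i,\zeta},\chi_x\rangle$. Therefore
\[
\Exp_{i,\zeta}\langle\phi_{i,\zeta},\chi_x\rangle\ge\frac1{2nm}\ge2\eta .
\]
Since $|\phi_{i,\zeta}|\le1/2$, we have $\langle\phi_{i,\zeta},\chi_x\rangle\ge\eta$ for at least a $2\eta$ fraction of the pairs $(i,\zeta)$. Fix such a pair and write $\phi=\phi_{i,\zeta}$.

Let $L=\{x':\langle\phi,\chi_{x'}\rangle\ge\eta/2\}$. This set is determined by $V,x,i,\zeta$, and it has size $\poly(n)$ by Lemma~\ref{l:soft}. View strings as integers. The product of $|x-x'|$ over $x'\in L\setminus\{x\}$ is positive and less than $2^{n|L|}$. Hence one of the first $n|L|$ primes, say $q$, divides none of its factors. The pair $f=(q,\,x\bmod q)$ fits in $O(\log n)$ bits, so a uniformly random $f$ equals it with probability $n^{-O(1)}$.

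Using $\Tab(x,i,\zeta)$ and one query to $V$, the algorithm $R$ can sample a bit with mean $g(y,b)$. It estimates these means and obtains $\hat\phi$ with $|\hat\phi(y)-\phi(y)|\le\eta/4$ for all $y$. By Hoeffding's inequality, $\poly(n,\lambda)$ samples make this fail with probability at most $2^{-\lambda}$. It then computes
\[
\hat L=\{x':\langle\hat\phi,\chi_{x'}\rangle\ge3\eta/4\}
\]
by Lemma~\ref{l:soft}. If the estimates are accurate, then $x\in\hat L\subseteq L$. So $x$ is the only element of $\hat L$ that matches $f$, and $R$ outputs it.
\end{proof}

We use two designs. For the rest of this section, let
\[
\rho=\lceil n^{1/8}\rceil,\qquad P=\lceil n^{1/4}\rceil .
\]
\begin{itemize}
\item $\NW_0$ and $\Tab_0$ refer to a weak $(\ell,\rho)$-design. By Theorem~\ref{t:design}, the seed length is $d_0=O(\log n)$.
\item $\NW_1$ and $\Tab_1$ refer to a weak $(\ell,1)$-design. By adding unused seed bits, we take the seed length to be a number $d_1=O(\log^3n)$ that depends only on $n$ and serves for every number of sets up to $n$.
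\end{itemize}

\begin{lemma}[Crude generator]\label{l:crude}
For $1\le m\le n$, the list $H_0(x)=\{\NW_0(x,z):z\in\bin^{d_0}\}$ is part of a polynomial-time $(n,m,\frac1{2n})$-generator with advice $\rho m+O(\log n)$ and cost $O(\log n)$.
\end{lemma}
\begin{proof}
If $T$ $\frac1{2n}$-avoids $H_0(x)$, then $V(z,w)=T(w)$ satisfies the hypothesis of Lemma~\ref{l:nw}. The encoder picks $i,\zeta,f$ at random and outputs them together with $\Tab_0(x,i,\zeta)$. The decoder runs $R$.
\end{proof}

\subsection{Cutting the String}

\begin{lemma}\label{l:cut}
For all sufficiently large $n$ and all $1\le m\le n$, there is a polynomial-time $(n,m,\frac1n)$-generator $(H_1,\Enc_1,\Dec_1)$ with advice $m+P$ and cost $O(\log n)$.
\end{lemma}

\begin{proof}
We have $\rho d_1+O(\log n)=o(P)$. So if $m\le d_1$, Lemma~\ref{l:crude} already suffices.

Let $m>d_1$. Take $\NW_1$ with $m-d_1$ output bits, and take $H_0$ with $d_1$ output bits. Define
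\[
G(u,z)=\bigl(z,\NW_1(u,z)\bigr)\in\bin^m,\qquad u_j=x_{[j]}0^{n-j}\quad(0\le j\le n),
\]
and
\[
H_1(x)=\{G(u_j,z):0\le j\le n,\ z\in H_0(x)\}.
\]
This list has size $n^{O(1)}$.

Suppose that $T$ $\frac1n$-avoids $H_1(x)$. Define tests on $d_1$ bits by $T_j(z)=T(G(u_j,z))$. Call $j$ \emph{low} if $\mu(T_j)\le\mu(T)-\frac1{2n}$. We make two observations.
\begin{enumerate}
\item[(i)] If $j$ is low, then Lemma~\ref{l:nw} applies to the string $u_j$ with $V=T$. Thus $u_j$ can be decoded under $T$ from $(i,\zeta,f,\Tab_1(u_j,i,\zeta))$. The length of this tuple is at most
\[
O(\log n)+d_1+(m-d_1)=m+O(\log n).
\]
\item[(ii)] If $j$ is not low, then every $z\in H_0(x)$ satisfies
\[
T_j(z)\le\mu(T)-\tfrac1n<\mu(T_j)-\tfrac1{2n}.
\]
By Lemma~\ref{l:crude}, $x$ can be decoded under $T_j$ from $\rho d_1+O(\log n)$ bits. An algorithm that knows $u_j$ can answer a query to $T_j$ with one query to $T$.
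\end{enumerate}

Let $j$ be the least index that is not low, or let $j=n+1$ if all indices are low. The advice begins with $j$, and continues as follows.
\begin{itemize}
\item If $j=n+1$, it contains the advice from (i) for $u_n=x$.
\item If $j=0$, it contains the advice from (ii). The decoder knows $u_0=0^n$.
\item Otherwise, it contains the advice from (i) for $u_{j-1}$, the $j$-th bit of $x$, and the advice from (ii) for $T_j$. The decoder recovers $u_{j-1}$, forms $u_j$, and then recovers $x$.
\end{itemize}
In each case the length is at most $m+\rho d_1+O(\log n)\le m+P$.

The encoder guesses $j$, and samples the one or two pieces of advice independently as in Lemmas~\ref{l:nw} and~\ref{l:crude}. It succeeds with probability $n^{-O(1)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:half}}

Let $n_0\ge16$ be a constant such that, for all $n\ge n_0$, Lemma~\ref{l:cut} holds and $\rho P\le\lfloor\sqrt n\rfloor$. We use induction on $n$, and choose $c$ at the end.

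If $n<n_0$ or $m\ge n$, let $H(x)=\{0^m\}$ and let the advice be $x$ itself. This is within the bounds once $c\ge n_0$. If $n\ge n_0$ and $m=0$, let $H(x)$ consist of the empty string; no test avoids it with a positive gap. From now on, assume $n\ge n_0$ and $1\le m<n$.

\paragraph{Construction.}
Put
\[
m_2=\min\{m,P\},\qquad m_1=m-m_2,\qquad n'=\lfloor\sqrt n\rfloor .
\]
Let $H_1$ be the generator of Lemma~\ref{l:cut} with $m_1$ output bits. If $m_1=0$, let $H_1(x)$ consist of the empty string. Let $(H',\Enc',\Dec')$ be the $(n',m_2,\frac12-\frac1{n'})$-generator given by the induction hypothesis.

Take $\NW_0$ with $m_2$ output bits. Its tables have $\rho m_2\le n'$ bits. Let $x^{i,\zeta}$ denote $\Tab_0(x,i,\zeta)$ padded with zeros to $n'$ bits. Define
\[
H_2(x)=\{\NW_0(x,z):z\in\bin^{d_0}\}\ \cup\ \bigcup_{i,\zeta}H'(x^{i,\zeta}),
\qquad
H(x)=H_1(x)\times H_2(x).
\]

\paragraph{Reconstruction.}
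Suppose that $T$ $(\frac12-\frac1n)$-avoids $H(x)$. Define a test on $m_1$ bits by
\[
\overline T(w_1)=\Exp_{w_2\sim\bin^{m_2}}[T(w_1,w_2)].
\]
Then $\mu(\overline T)=\mu(T)$, and a query to $\overline T$ can be answered by sampling $w_2$ and querying $T$ once. The first bit of the advice selects one of two cases.

\emph{Case 1: $\overline T$ $\frac1n$-avoids $H_1(x)$.} Then $m_1>0$, and so $m_2=P$. By Lemma~\ref{l:cut}, $x$ can be decoded under $\overline T$ from $m_1+P=m$ bits.

\emph{Case 2: some $w_1\in H_1(x)$ has $\overline T(w_1)>\mu(T)-\frac1n$.} Let $T'(w_2)=T(w_1,w_2)$, so that $\mu(T')=\overline T(w_1)$. Every $w_2\in H_2(x)$ satisfies
\[
T'(w_2)\le\mu(T)-\Bigl(\frac12-\frac1n\Bigr)<\mu(T')-\Bigl(\frac12-\frac2n\Bigr).
\]
Since $n\ge16$, the gap $\frac12-\frac2n$ is at least $\frac1{2n}$ and at least $\frac12-\frac1{n'}$. This has two consequences.
\begin{itemize}
\item Lemma~\ref{l:nw} applies to $\NW_0$ with $V(z,w_2)=T'(w_2)$. So for an $n^{-O(1)}$ fraction of the triples $(i,\zeta,f)$, the algorithm $R$ recovers $x$ from $(i,\zeta,f)$ and $x^{i,\zeta}$.
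\item For every $(i,\zeta)$, the test $T'$ $(\frac12-\frac1{n'})$-avoids $H'(x^{i,\zeta})$. So with probability at least $(n')^{-c}$, the output $\alpha'$ of $\Enc'(x^{i,\zeta})$ decodes to $x^{i,\zeta}$ under $T'$.
\end{itemize}
The advice is $(w_1,i,\zeta,f,\alpha')$. The decoder uses $w_1$ to simulate $T'$. It runs $\Dec'$ to obtain $x^{i,\zeta}$, and then runs $R$ to obtain $x$.

The encoder guesses the case. In Case~1 it runs $\Enc_1$. In Case~2 it picks $w_1\in H_1(x)$ and $(i,\zeta,f)$ at random, and runs $\Enc'(x^{i,\zeta})$.

\paragraph{Parameters.}
There is a constant $c'$, independent of $c$, such that
\begin{itemize}
\item the advice has length at most $m_1+c'\log n+(m_2+c\log n')$,
\item the list has size at most $n^{c'}(n')^c$, and
\item the encoder succeeds with probability at least $n^{-c'}(n')^{-c}$.
\end{itemize}
Since $\log n'\le\frac12\log n$, the choice $c=\max\{2c',n_0\}$ completes the induction.

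It remains to bound the running times. The algorithm $H$ makes $n^{O(1)}$ recursive calls on inputs of length at most $\sqrt n$, so the exponents form a geometric series and the total time is polynomial. The encoder and the decoder each make at most one recursive call, so the recursion has depth $O(\log\log n)$. Each level increases $\lambda$ by one, and answers each query to a derived test with a single query to its own test. Hence they also run in polynomial time. \qed

\subsection{Small Gaps and Optimality}\label{s:general}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The cases $m=0$ and $m\ge n$ are trivial, as above. Let $1\le m<n$, and let $H^*$ be the generator of Theorem~\ref{t:half}. Let $B$ be the multiset of Theorem~\ref{t:bias} with $\varepsilon=1/(5k)$, and define
\[
H(x)=\{w\oplus b:w\in H^*(x),\ b\in B\}.
\]
Suppose that $T$ $(1/k)$-avoids $H(x)$, and write $\mu=\mu(T)$. Note that $\mu\ge1/k$.

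The set $S=\{w:T(w)\ge\mu-\frac1{2k}\}$ has density $\delta_S\ge\frac1{2k}$, because $\mu\le\delta_S+\mu-\frac1{2k}$. Let $Z$ be the set of $w$ such that $w\oplus b\notin S$ for all $b\in B$, and let $\delta_Z$ be its density. The Cayley graph of $B$ has no edge between $Z$ and $S$, and its nontrivial normalized eigenvalues are at most $\varepsilon$ in absolute value. By the expander mixing lemma, $\delta_Z\delta_S\le\varepsilon\sqrt{\delta_Z\delta_S}$. Hence $\delta_Z\le2k\varepsilon^2\le1/10$.

Let $\theta\in[0,1]$ be a multiple of $\frac1{8k}$ within $\frac1{16k}$ of $\mu-\frac3{4k}$. Let $\hat T(w)$ be the acceptance probability of the following procedure. Estimate $T(w\oplus b)$ for all $b\in B$, so that with probability at least $9/10$ every estimate is within $\frac1{8k}$ of its true value. Accept if some estimate is at least $\theta$.

For $w\in H^*(x)$, all the true values are at most $\mu-\frac1k$, so $\hat T(w)\le1/10$. For $w\notin Z$, some true value is at least $\mu-\frac1{2k}$, so $\hat T(w)\ge9/10$. Therefore $\mu(\hat T)\ge0.81$, and $\hat T$ $\frac12$-avoids $H^*(x)$.

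Given $\theta$, a query to $\hat T$ can be answered in time $\poly(nk)$ with an oracle for $T$. The advice consists of $\theta$, which takes $O(\log(2k))$ bits and is guessed by the encoder, followed by the advice of Theorem~\ref{t:half} for $\hat T$.
\end{proof}

The advice length is optimal up to the logarithmic term, even for unbounded decoders.

\begin{proposition}\label{p:lower}
Every $(n,m,\frac12)$-generator with advice $a$ and integer cost $s<m\le n$ satisfies $a>m-s-2$.
\end{proposition}
\begin{proof}
Take a set $X$ of $2^{m-s-1}$ strings of length $n$. Let $T$ be $0$ on $\bigcup_{x\in X}H(x)$ and $1$ elsewhere. Then $\mu(T)\ge1/2$, so $T$ $\frac12$-avoids $H(x)$ for every $x\in X$. Distinct strings of $X$ need distinct advice, and there are fewer than $2^{a+1}$ advice strings.
\end{proof}

\section{Compression and Symmetry of Information for \texorpdfstring{$\rK^\poly$}{rK poly}}

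In this section, we prove Theorems~\ref{t:equiv} and~\ref{t:soi}. We write $H_{m,k}$ for the generator of Theorem~\ref{t:main} with parameters $m$ and $k$.

\subsection{Technical Lemmas}

\begin{proposition}\label{p:avg}
Suppose that $\MINKT$ has an errorless randomized heuristic scheme, in the sense of \cite{BT06}, for uniformly random $w\in\bin^N$ and all parameters $N,\tau,s$. Then an incompressibility tester exists.
\end{proposition}
\begin{proof}
After the usual error reduction, the scheme gives a wrong answer with probability at most $1/100$ on every input. It reports failure with probability at most $1/50$ over $w$ and its coins. Let $s=\lfloor N-7\log\tau\rfloor$. The tester outputs $1$ if $s<0$ or the scheme answers ``no'' on $(w,1^\tau,1^s)$, and outputs $0$ otherwise. Condition (a) holds with $b=7$. Condition (b) holds because at most a $2^{-6}$ fraction of all $w$ have $\K^\tau(w)\le s$.
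\end{proof}

The next lemma passes from $\K^t$ to $\pK^t$ by placing the coins in the input, as in \cite{GKLO22}.

\begin{lemma}\label{l:test}
Suppose that an incompressibility tester exists. There is a constant $e$ such that, for all $t\ge2$ and $m\le t$, there is a test $T_{m,t}$ on $m$ bits that $\frac12$-avoids the set
\[
\{w\in\bin^m:\pK^t(w)\le m-e\log t\}.
\]
Its oracle can be implemented by a fixed randomized algorithm in time $\poly(t)$.
\end{lemma}
\begin{proof}
Let $A$ be the tester, and let $\tau=\tau(t)\ge2t$ be a sufficiently large polynomial. Define
\[
T_{m,t}(w)=\Prob_{r\sim\bin^t,\,A}[A(rw,1^\tau)=1].
\]
By condition (b), $\mu(T_{m,t})\ge9/10$.

Let $w$ be in the set. For at least $2/3$ of all $r$, some $\Pi$ of length at most $m-e\log t$ makes $U(\Pi;r)$ print $w$ within $t$ steps. For such $r$, a deterministic program that contains $t$, $r$, and $\Pi$ prints $rw$. Hence
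\[
\K^\tau(rw)\le t+m-e\log t+O(\log t)\le|rw|-b\log\tau
\]
if $e$ is large enough. By condition (a), $T_{m,t}(w)\le\frac13+\frac23\cdot\frac1{10}=\frac25$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:equiv}}

We show the implications $1\Rightarrow3\Rightarrow2\Rightarrow1$ and $3\Rightarrow4\Rightarrow1$. Whenever an algorithm below estimates probabilities by sampling, it takes enough samples that, with probability at least $99/100$, all its estimates are within $1/30$ of the true values.

\paragraph{Item~\ref{i:tester} $\Rightarrow$ Item~\ref{i:compress}.}
Let $n=|x|$. The \emph{literal program}, which contains $x$, has length $n+O(1)$. So we may assume $n\ge2$.

For $m<n$, every $w\in H_{m,2}(x)$ is computable in time $\poly(n)$ from $x$, $m$, and its index in the list. By Fact~\ref{f:closure}, there are a constant $c_1$ and a polynomial $t_1=t_1(t)\ge t$, independent of $x$ and $m$, such that
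\[
\pK^{t_1}(w)\le\pK^t(x)+c_1\log t .
\]
Let $m^*=\pK^t(x)+\lceil c_1\log t+e\log t_1\rceil$. If $m^*\ge n$, the literal program is short enough. Otherwise, Lemma~\ref{l:test} shows that $T_{m^*,t_1}$ $\frac12$-avoids $H_{m^*,2}(x)$.

For $m<n$ and an advice string $\alpha$, let $\Pi_{m,\alpha}$ be the program that contains $n,m,t,\alpha$ and runs $\Dec(\alpha,1^{10})$, implementing the oracle $T_{m,t_1}$ with its own coins. It has length $|\alpha|+O(\log t)$ and runs in time $\poly(t)$. By Theorem~\ref{t:main}, for $m=m^*$ and with probability at least $(2n)^{-c}$ over $\alpha\sim\Enc(x)$, this program has length $\pK^t(x)+O(\log t)$ and prints $x$ with probability at least $1-2^{-10}$.

The compressor does not know $m^*$, so it tries every $m\in[n-1]$. For each $m$, it draws $10\lceil(2n)^c\rceil$ advice strings and estimates the probability that each resulting program prints $x$. It outputs the shortest among the literal program and the programs whose estimate is at least $3/4$.

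If the estimates are accurate, the output prints $x$ with probability at least $2/3$. If a good advice string for $m^*$ was also drawn, the output has the required length. The total failure probability is below $1/10$.

\paragraph{Item~\ref{i:compress} $\Rightarrow$ Item~\ref{i:gap}.}
Let $p_0$ be the polynomial of Item~\ref{i:compress}. On input $(x,1^s,1^t)$, run the compressor to obtain $\Pi$, and estimate the probability that $\Pi$ prints $x$ within $p_0(t)$ steps. Accept if $|\Pi|\le s+\log p_0(t)$ and the estimate is at least $3/5$.

On a $\mathsf{YES}$ instance, $\pK^t(x)\le\rK^t(x)\le s$, so we accept with probability at least $0.89$. Conversely, suppose that we accept with an accurate estimate. Then $\Pi$ prints $x$ with probability at least $17/30$. Taking the majority of a constant number of runs gives $\rK^{p(t)}(x)\le s+\log p(t)$ for a suitable polynomial $p$. So a $\mathsf{NO}$ instance is accepted with probability at most $1/100$.

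\paragraph{Item~\ref{i:gap} $\Rightarrow$ Item~\ref{i:tester}.}
Reduce the error of the algorithm in Item~\ref{i:gap} to $1/100$. On input $(w,1^\tau)$ with $|w|=N$, let $s=N-\lceil\log p(\tau)\rceil-8$. Output $1$ if $s<0$ or the algorithm rejects $(w,1^s,1^\tau)$, and output $0$ otherwise.

For a large enough constant $b$, we have $N-b\log\tau\le s$. Since $\rK^\tau\le\K^\tau$, condition (a) follows. Fewer than $2^{N-7}$ strings have $\rK^{p(\tau)}(w)\le N-8$, and all other strings give $\mathsf{NO}$ instances. This proves condition (b).

\paragraph{Item~\ref{i:compress} $\Rightarrow$ Item~\ref{i:coding}.}
Let $q$ be the polynomial of Theorem~\ref{t:loz}, enlarged so that $q(n)\ge n+1$. The encoder runs the compressor on $(x,1^{q(n)})$. The decoder runs the resulting program for the stated number of steps.

\paragraph{Item~\ref{i:coding} $\Rightarrow$ Item~\ref{i:tester}.}
For $|w|<n$, let $\mathrm{pad}_n(w)=w10^{n-|w|-1}$. Let $J\le2n$ be the least power of two above $n$. Sample $\D_n$ as follows. Pick $j\in\{0,\dots,J-1\}$ and $\Pi\in\bin^j$ uniformly, and run $\Pi$ for $n$ steps with an all-zero random tape. If it prints a string $w$ with $|w|<n$, output $\mathrm{pad}_n(w)$. Otherwise, output $0^n$. Let $(E,D)$ be the scheme that Item~\ref{i:coding} provides for this family.

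On input $(w,1^\tau)$ with $|w|=N$, the tester sets $n=\tau+1$ and runs $E(\mathrm{pad}_n(w))$ three times. For each codeword, it estimates the probability that $D$ decodes it to $\mathrm{pad}_n(w)$. It outputs $0$ if some codeword has length at most $N-10$ and an estimate of at least $3/5$. Otherwise, it outputs $1$.

If $\K^\tau(w)\le N-b\log\tau$, then
\[
\log\frac1{\D_n(\mathrm{pad}_n(w))}+\log p(n)\le N-b\log\tau+\log(2n)+\log p(n)\le N-10
\]
for large enough $b$. So the tester outputs $1$ with probability at most $10^{-3}+10^{-2}$, which proves condition (a).

A codeword decodes to at most one string with probability above $1/2$. Hence fewer than $2^{N-9}$ strings $w$ can lead to output $0$ when the estimates are accurate. This proves condition (b). \qed

\subsection{Proof of Theorem~\ref{t:soi}}

The first inequality is immediate from Item~\ref{i:compress} of Theorem~\ref{t:equiv}. For the second, we use the hybrid argument of \cite{Hir22,GK22} with our generator.

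Let $s=\pK^t(xy)$. For $m_1\le m\le2t$, every string in $H_{m_1,4}(x)\times H_{m-m_1,4}(y)$ is computable in time $\poly(t)$ from $xy$ and $O(\log t)$ further bits. By Fact~\ref{f:closure}, there are a constant $c_1$ and a polynomial $t_1\ge2t$ such that all these strings have $\pK^{t_1}$ complexity at most $s+c_1\log t$. Set
\[
m=s+\lceil c_1\log t+e\log t_1\rceil .
\]
If $m>2t$, then $2n\le s+O(\log t)$, and literal programs for $x$ and $y$ prove the inequality. So assume $m\le2t$. By Lemma~\ref{l:test}, the test $T=T_{m,t_1}$ $\frac12$-avoids $H_{m_1,4}(x)\times H_{m-m_1,4}(y)$ for every $0\le m_1\le m$.

For $0\le j\le m$, define a test on $j$ bits by $\overline T_j(w_1)=\Exp_{w_2}[T(w_1,w_2)]$. Its average is $\mu(T)$. Call $j$ \emph{avoided} if $\overline T_j$ $\frac14$-avoids $H_{j,4}(x)$. The index $0$ is not avoided, and the index $m$ is avoided. Hence there is $m_1<m$ such that $m_1$ is not avoided and $m_1+1$ is.

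Since $m_1+1$ is avoided, Theorem~\ref{t:main} gives
\[
\rK^{\poly(t)}(x)\le m_1+O(\log t).
\]
Since $m_1$ is not avoided, some $w_1\in H_{m_1,4}(x)$ has $\overline T_{m_1}(w_1)>\mu(T)-\frac14$. Every $w_2\in H_{m-m_1,4}(y)$ satisfies $T(w_1,w_2)\le\mu(T)-\frac12$. So the test $T(w_1,\cdot)$ $\frac14$-avoids $H_{m-m_1,4}(y)$. A program that is given $x$ can compute $w_1$ from its index in the list, and can therefore implement this test. Theorem~\ref{t:main} now gives
\[
\rK^{\poly(t)}(y\mid x)\le m-m_1+O(\log t).
\]
The two bounds add up to $m+O(\log t)=\pK^t(xy)+O(\log t)$. \qed

\end{document}
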